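# Nonperturbative intermittency in passive vector turbulence with pressure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a passive vector field with pressure, advected by the Kraichnan ensemble, is intermittent. No small parameter is used. The result covers the dimensions $d\ge2$, roughness exponents $0<\xi<2$ and stretching parameters $\mathcal A$ for which the leading exponent of the pair correlation function is real and simple, and the forcing may be anisotropic. Normalized absolute moments of every order above two grow at least as a power of the scale ratio, while those of order below two decay as a power. The same proof establishes anomalous scaling of the structure functions in Kraichnan's scalar model for all $\xi$ and $d$.

---

The rapid-change model of a passive scalar [1] is the standard example of anomalous scaling derived from an equation of motion. Its exponents have been obtained from zero modes [2] and from the renormalization group [3]; see the review [4]. These derivations are expansions about solvable limits, such as $\xi\to0$ or $d\to\infty$. Rigorous work has clarified the second moments [5,6], and two recent papers concern higher ones. Bagnara and Pappalettera [7] find initial data for which the unforced scalar violates normal scaling, and point out that this gives no information about the forced steady state. Armstrong and Zahedi [8] prove anomalous scaling, with leading-order exponents, for a scalar in a frozen flow whose Hurst exponent is small.

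A vector version of the model, with a pressure term of adjustable strength, was introduced by Adzhemyan, Antonov, Mazzino, Muratore-Ginanneschi and Runov [9]. They derived an exact equation for the pair exponent and calculated the higher-order exponents to first order in $\xi$. Related work treats the case without stretching [10], the anisotropic sectors and the instability threshold [11], finite correlation time [12], and order $\xi^2$ in the magnetic case [13]. For the latter there is also a rigorous second-moment theory [14]. To our knowledge, intermittency of the forced field at finite $\xi$ and $d$ has not been proved in any of these vector models, or in the scalar one. The purpose of this Letter is to prove it.

The solenoidal field $\mathbf u$ vanishes initially and obeys

$$
\partial_t\mathbf u+(\mathbf v\cdot\nabla)\mathbf u-\mathcal A(\mathbf u\cdot\nabla)\mathbf v+\nabla\mathcal P=\kappa\Delta\mathbf u+\mathbf f \tag{1}
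$$

in $\mathbb R^d$, in the Stratonovich sense, with $\kappa>0$. The values $\mathcal A=1,0,-1$ give the magnetic model, the model without stretching and the linearized Navier–Stokes equation. The velocity is Gaussian and white in time, with spatial covariance

$$
D_{\alpha\beta}(\mathbf x)=\int d\mathbf p\,D(p)P_{\alpha\beta}(\mathbf p)e^{i\mathbf p\cdot\mathbf x},\qquad D(p)=(p^2+m^2)^{-(d+\xi)/2}. \tag{2}
$$

Here $P$ is the transverse projector, $p=|\mathbf p|$, and $m>0$ is an infrared cutoff. The forcing is Gaussian, homogeneous, solenoidal, white in time and independent of $\mathbf v$. Its scale $L$ is our unit of length. We assume that its spectrum $\hat F(\mathbf k)$ is continuous, is $O(k^2)$, vanishes for $k>1$, and is positive definite on vectors normal to $\mathbf k$ for $0<k<1$. It need not be isotropic.

We write $\omega=2-\xi$ and $\ell=\kappa^{1/\xi}$. Measuring length in units of $R$ and time in units of $R^\omega$ preserves the unforced problem, with $m\to mR$ and $\kappa\to\kappa R^{-\xi}$. Positive constants $K$ and $c$ may change from line to line. They never depend on $m$, $\kappa$, or the scale and time of observation.

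We first recall the pair exponent, in Fourier form. Let $\mathbf q=\mathbf k+\mathbf p$ and let $\theta$ be the angle between $\mathbf k$ and $\mathbf q$. The gain and loss kernels of the equation for the spectrum, derived below, are

$$
\begin{aligned}
G&=\frac{\sin^2\theta}{(d-1)p^2}\Big[(d-2)k^2(q^2+\mathcal A^2p^2)+(\mathbf k\cdot\mathbf q-\mathcal A\,\mathbf k\cdot\mathbf p)^2\Big],\\
V&=\frac{\sin^2\theta}{(d-1)p^2}\Big[(d-2)k^2q^2+(\mathbf k\cdot\mathbf q-\mathcal A\,\mathbf k\cdot\mathbf p)(\mathbf k\cdot\mathbf q+\mathcal A\,\mathbf q\cdot\mathbf p)\Big].
\end{aligned}\tag{3}
$$

The spectrum $k^{-d-z}P(\mathbf k)$ is a zero mode when $\Phi(z)=0$, where

$$
\Phi(z)=\int_0^\infty\Omega_z(\rho)\,\frac{d\rho}{\rho^{1+\xi}},\qquad
\Omega_z(\rho)=\int_{S^{d-1}}d\mathbf n\,\big[q^{-d-z}G-V\big]_{k=1,\ \mathbf p=\rho\mathbf n}. \tag{4}
$$

Terms odd in $\mathbf p$ cancel in the angular integral, so $\Omega_z=O(\rho^2)$ at small $\rho$. As $\rho\to\infty$, the angular means of $V$ and $G$ tend to $\mathcal N/[d(d+2)]$ and $\mathcal N'/[d(d+2)]$, with

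$$
\mathcal N=d^2+\mathcal A^2+\mathcal Ad-3,\qquad \mathcal N'=(d^2-4)(1+\mathcal A^2)+(1-\mathcal A)^2 . \tag{5}
$$

The $\rho$ integral therefore converges absolutely for $-d-\xi<z<z_*$, where $z_*=0$ if $\mathcal A\ne0$ and $z_*=2$ if $\mathcal A=0$. Since $G\ge0$, the function $\Phi$ is strictly convex, and it tends to $+\infty$ at $z_*$. One has $\mathcal N>0$ except at $(d,\mathcal A)=(2,-1)$. We exclude that point, where no steady inertial range is found [9,11]. Our hypothesis is

$$
\Phi(z)<0\quad\text{for some } z\in(-d-\xi,\,z_*), \tag{6}
$$

and $\zeta$ denotes the largest root of $\Phi$ in this interval. For $\mathcal A\neq0$ it is the exponent $\zeta_2^+$ of Ref. [9].

Condition (6) holds for small $\xi$, because $\xi\Phi(z)$ tends to a negative multiple of $\mathcal N$ for $-d<z<0$. For $\mathcal A=0$ it holds for every $\xi$. Indeed $G=V$ gives $\Phi(-d)=0$, and the inversion $\mathbf q\to\mathbf q/q^2$ gives $\Phi(2-\xi)=-\Phi(2-\xi)$, so that $\zeta=2-\xi$. By continuity it holds for any given $\xi$ when $|\mathcal A|$ is small. In three dimensions it holds for $\xi<1$ at $\mathcal A=1$ [15]. Published numerical solutions of the root equation in $d=3$ give $\xi\lesssim0.345$ at $\mathcal A=-1$ [11], and all $\xi$ for $-0.581<\mathcal A<0.613$ [9].

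For $\mathcal A\ne0$, let $U_r$ be a component of $\mathbf u$ smoothed over the scale $r$ by a fixed Schwartz kernel of unit integral. For $\mathcal A=0$, let $U_r$ be the increment of a component across a distance $r$. Our result is the following.

*Under condition (6) there are an exponent $\mu=\mu(d,\xi,\mathcal A)>0$ and constants $K,T_0$ such that, for $K\ell\le r\le1$ and at every time $T_0\le T\le m^{-\omega}$,*

$$
K^{-1}r^{\zeta}\le\langle U_r^2\rangle\le Kr^{\zeta},\qquad \langle|U_r|\rangle\le Kr^{\mu}\,\langle U_r^2\rangle^{1/2}. \tag{7}
$$

*If $\mathcal A\neq0$ and $K\ell\le1$, the unsmoothed components $u_\alpha$ satisfy (7) with $r$ replaced by $\ell$.*

The bounds are uniform, so they survive the limit $m\to0$ followed by $T\to\infty$, which is the steady regime of Ref. [9]. Restoring $L$, Hölder's inequality turns (7) into

$$
\frac{\langle|U_r|^n\rangle}{\langle U_r^2\rangle^{n/2}}\ \ge\ K^{2-n}\Big(\frac Lr\Big)^{\mu(n-2)}\qquad\text{for all } n>2. \tag{8}
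$$

The reverse inequality holds for $1\le n<2$, and the ratio is at most $K^n(r/L)^{\mu n}$ for $0<n<1$. Thus any scaling exponents $\langle|U_r|^n\rangle\propto r^{\zeta_n}$ must obey $\zeta_n\le n\zeta/2-\mu(n-2)$ for $n>2$.

The idea of the proof is that the zero mode defines a norm whose square is conserved on average in the inertial range. We show that the average of the norm itself drops by a fixed factor in every octave of scales. Fractional moments combined with a change of measure are a familiar tool for directed polymers [16]. Evolving negative Sobolev norms in Fourier space follows Refs. [5,14].

Let $U=(\mathbf g,\mathbf u(T))$ be a linear observable, where $(\cdot,\cdot)$ is the $L^2$ product. Then $U=\int_0^T(\phi_t,\mathbf f(T-t))\,dt$, where

$$
\partial_t\phi=P\big[(\mathbf v\cdot\nabla)\phi-\mathcal A\,v_\alpha\nabla\phi_\alpha\big]+\kappa\Delta\phi,\qquad\phi_0=P\mathbf g, \tag{9}
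$$

and the time-reversed velocity again has the law (2). At fixed $\mathbf v$, the variable $U$ is Gaussian with variance $X=\int_0^T(\phi_t,F*\phi_t)\,dt$. Hence $\langle U^2\rangle=\langle X\rangle$ and $\langle|U|\rangle\le\langle X^{1/2}\rangle$.

Put $s=(d+\zeta)/2$ and $\sigma=z_*-\zeta>0$; note that $2s>-\xi$. Fix $0<a<\min(1,\xi,\omega,\sigma)$ with $\Phi(\zeta-a)<0$ and $a<2s+\xi$. We work with

$$
\hat\psi_t(\mathbf k)=e^{-K_0m^\omega t}\,k^{-s}\,\hat\phi_t(\mathbf k).
$$

The constant $K_0$ is chosen below. The exponential lies between $e^{-K_0}$ and $1$ for $t\le T$. A velocity field $\mathbf w=\int\hat{\mathbf w}(\mathbf p)e^{i\mathbf p\cdot\mathbf x}d\mathbf p$ acts on $\psi$ through the operator $B_{\mathbf w}$ with Fourier kernel $i\,b(\mathbf q,\mathbf k;\hat{\mathbf w}(\mathbf q-\mathbf k))$, where

$$
b(\mathbf q,\mathbf k;\mathbf e)=(k/q)^s\,P(\mathbf q)\big[(\mathbf e\cdot\mathbf k)-\mathcal A\,\mathbf k\otimes\mathbf e\big]P(\mathbf k). \tag{10}
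$$

Let $\sum_{\mathbf e}$ run over an orthonormal basis normal to $\mathbf p$. The traces of $\sum_{\mathbf e}b^{T}b$ and $\sum_{\mathbf e}b(\mathbf k,\mathbf q;\mathbf e)\,b(\mathbf q,\mathbf k;\mathbf e)$ are $(d-1)(k/q)^{2s}G$ and $(d-1)V$, with $G$ and $V$ as in (3). By isotropy, both matrices become multiples of $P(\mathbf k)$ after integration over the directions of $\mathbf p$. Writing $\mathbf v\,dt=\sum_i\mathbf w_i\,dW_i$ and $B_i=B_{\mathbf w_i}$, we obtain the Itô equation

$$
d\psi=-\tfrac12(\Gamma+\gamma)\psi\,dt+\sum_iB_i\psi\,dW_i , \tag{11}
$$

where $\Gamma=\sum_iB_i^*B_i$ and $\gamma=2\kappa k^2+\gamma_m$ are the Fourier multipliers given by

$$
\Gamma=\int d\mathbf p\,D\,(k/q)^{2s}G,\qquad \gamma_m=2K_0m^\omega+\int d\mathbf p\,D\,\big[V-(k/q)^{2s}G\big].
$$

Angular integrations are always performed first. With $\Theta(x)=(1+x^{-2})^{-(d+\xi)/2}$, we have

$$
\int d\mathbf p\,D\big[(k/q)^{d+z}G-V\big]=k^\omega\!\int_0^\infty\!\Omega_z(\rho)\,\Theta(\rho k/m)\frac{d\rho}{\rho^{1+\xi}}=\Phi(z)k^\omega+O(m^\omega), \tag{12}
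$$

uniformly in $k$, since $1-\Theta\le K\min(1,x^{-2})$ and $\Omega_z=O(\rho^2)$ at the origin. Choose $K_0$ so that $2K_0m^\omega$ dominates the error for $z=\zeta$ and $z=\zeta-a$. As $x\Theta'(x)$ is bounded,

$$
0\le\gamma_m\le Km^\omega,\qquad|\nabla\gamma_m|\le Kk^{\omega-1}. \tag{13}
$$

Two properties of $b$ will be used repeatedly. For $p\le k/2$ and fixed $\mathbf e$, it is smooth and homogeneous of degree one, and it equals $(\mathbf e\cdot\mathbf k)P(\mathbf k)$ at $\mathbf p=0$. Only the even part in $\mathbf p$ of an integrand matters; we refer to this as parity. In general $|b|\le K\bar b$, where $\bar b=k(k/q)^s$ for $\mathcal A\ne0$. For $\mathcal A=0$ we may take $\bar b=\min(k,q)(k/q)^s$, because $\mathbf e\cdot\mathbf k=\mathbf e\cdot\mathbf q$. A $\mathbf k$ derivative at fixed $\mathbf p$ costs a factor $K(k^{-1}+q^{-1})$. Direct integration gives

$$
\int_{p\ge k/3}D\,\bar b^2\,d\mathbf p\le Kk^\omega,\qquad \int_{q\le q_0}D\,\bar b^2\,d\mathbf p\le Kk^\omega(q_0/k)^\sigma\quad(q_0\le2k/3). \tag{14}
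$$

For fixed $m,\kappa>0$, Eq. (11) is coercive in the triple $H^1\subset L^2\subset H^{-1}$, since $\gamma\ge2\kappa k^2$. It therefore has a unique solution, continuous in $L^2$ and square integrable in $H^1$, to which Itô's formula applies [17]. Write $O[\psi]=(\psi,O\psi)$, and read operator inequalities as inequalities of these forms on solenoidal fields. Then $\partial_t\langle O[\psi]\rangle=\langle(\mathcal LO)[\psi]\rangle$, with

$$
\mathcal LO=\sum_iB_i^*OB_i-\tfrac12\{\Gamma+\gamma,O\}.
$$

The first step is to control the wavenumbers of $\psi$. On a radial multiplier $y(k)$,

$$
\mathcal Ly=\int d\mathbf p\,D\,(k/q)^{2s}G\,\big[y(q)-y(k)\big]-\gamma\,y(k). \tag{15}
$$

The rates are nonnegative, so $\mathcal L\min(y_1,y_2)\le\mathcal Ly_1$ wherever $y_1\le y_2$. By (12),

$$
\mathcal L1=-\gamma\le0,\qquad\mathcal Lk^a\le-k^a(ck^\omega+2\kappa k^2).
$$

In particular, $\|\psi_t\|^2$ and $\|\psi_t\|$ are supermartingales. Applying (15) to truncations of $k^a$ gives

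$$
\langle k^a[\psi_t]\rangle+\int_{t'}^t\big\langle\big(ck^{\omega+a}+2\kappa k^{2+a}\big)[\psi]\big\rangle\le\langle k^a[\psi_{t'}]\rangle . \tag{16}
$$

Take $\|\psi_0\|=1$. Hölder's inequality gives $\langle k^{\omega+a}[\psi]\rangle\ge\langle k^a[\psi]\rangle^{1+\omega/a}$, so (16) yields the first of the bounds

$$
\langle k^a[\psi_t]\rangle+\int_t^\infty\langle k^{\omega+a}[\psi]\rangle\le Kt^{-a/\omega},\qquad\int_0^t\langle k^{\omega-a}[\psi]\rangle\le Kt^{a/\omega}. \tag{17}
$$

The second follows by using $k^{\omega-a}\le t^{-1+a/\omega}+t^{2a/\omega}k^{\omega+a}$ on each interval $[t,2t]$ and summing over dyadic intervals.

The assumptions on the forcing give $k^{2s}\hat F\le Kk^{\omega+a}1_{k\le1}$. The weight $y=\min(k^a,1)$ satisfies $\mathcal Ly\le-ck^{\omega+a}1_{k<1}$. Consequently

$$
X\le K\int_0^\infty\big(k^{\omega+a}1_{k\le1}\big)[\psi_t]\,dt,\qquad \langle X\rangle\le K\,y[\psi_0]\le K\|\psi_0\|^2 . \tag{18}
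$$

The second step is to show that $\psi$ stays localized in space. We remove the sweeping by a quasi-Lagrangian change of frame [18]. Let $\mathbf v^<$ be the part of $\mathbf v$ with $p\le1$, and let $\mathbf D^<_\alpha(\mathbf x)$ be the columns of its covariance. Define

$$
d\mathbf x_t=-\mathbf v^<(\mathbf x_t,t)\,dt,\qquad \mathbf x_0=0,\qquad \tilde\psi_t(\mathbf x)=\psi_t(\mathbf x+\mathbf x_t).
$$

The velocity is homogeneous and white in time, so its translate by $\mathbf x_t$ has the same law. The translation changes neither $X$ nor the form of any Fourier multiplier.

Choose an even function $0\le h\le1$ with $h(0)=1$, whose Fourier transform is smooth and supported in the unit ball. Choose a smooth radial cutoff $0\le\chi\le1$, equal to $0$ for $k\le8$ and to $1$ for $k\ge16$. The operator $O_\rho=\chi(\rho k)\,h(\mathbf x/\rho)\,\chi(\rho k)$ satisfies $0\le O_\rho\le\chi(\rho k)^2$. We claim that for $\kappa\le1$ and $\rho\ge1$,

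$$
\big\langle(1-O_\rho)[\tilde\psi_t]\big\rangle\le(1-O_\rho)[\psi_0]+K(1+t)\,\rho^{-a}\|\psi_0\|^2 . \tag{19}
$$

Rescale by $\rho$, so that $\mathbf v^<$ contains the modes $p\le\rho$. Put $O=O_1$, and let $\tilde{\mathcal L}$ be the generator in the moving frame. In view of (17), it suffices to show, uniformly in $m>0$, $\kappa\le1$ and $\rho\ge1$, that

$$
\tilde{\mathcal L}(1-O)\le K(1+k^{\omega-a}). \tag{20}
$$

Let subscripts on $h$ denote derivatives, and let $\mathrm{Re}$ denote the symmetric part of an operator. Itô's formula gives $\tilde{\mathcal L}1=-\gamma$ and

$$
\tilde{\mathcal L}O=-\tfrac12\{\gamma,O\}+\Big(\sum_iB_i^*OB_i-\tfrac12\{\Gamma,O\}\Big)+\tfrac12\chi D^<_{\alpha\beta}(0)h_{\alpha\beta}\chi+2\,\mathrm{Re}\,\chi h_\alpha\chi B_{\mathbf D^<_\alpha}. \tag{21}
$$

We examine kernels from $\mathbf k$ to $\mathbf k'=\mathbf k+\boldsymbol\eta$. A prime means that $\mathbf k$ and $\mathbf q$ are both shifted by $\boldsymbol\eta$. Call a term *admissible* if the modulus of its form is bounded by the right side of (20). By Schur's test, a kernel supported in $\eta\le2$ and bounded by $K(1+k)^{\omega-a}$ is admissible.

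The operator $\frac12\{\gamma,O\}$ is the sum of $\sqrt\gamma\,O\sqrt\gamma\le\gamma$ and an operator with kernel $\frac12(\sqrt{\gamma'}-\sqrt\gamma)^2\chi'\chi\,\hat h(\boldsymbol\eta)$. The latter is admissible by (13), because $(\sqrt{\gamma'}-\sqrt\gamma)^2\le2\kappa+|\gamma_m'-\gamma_m|$. The terms with $\gamma$ thus obey (20).

The bracket in (21) has the kernel $\hat h(\boldsymbol\eta)\int d\mathbf p\,D\sum_{\mathbf e}N$, where

$$
N=\chi(q')\chi(q)\,b'^Tb-\tfrac12\chi(k')\chi(k)\big[b'^Tb'P(\mathbf k)+P(\mathbf k')\,b^Tb\big].
$$

At $\mathbf p=0$ it reduces to $N_0=-\frac12(\mathbf e\cdot\boldsymbol\eta)^2\chi(k')\chi(k)P(\mathbf k')P(\mathbf k)$. Integrating $N_0$ in place of $N$ gives the operator $\frac12\chi D_{\alpha\beta}(0)h_{\alpha\beta}\chi$. The difference $N-N_0$ is admissible, as one sees in three regions.

(i) If $k\le4$, only the first term of $N$ survives, and it requires $p\ge4$. Its integral is bounded because $2s+\xi>0$.

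(ii) If $k\ge4$ and $p\le k/2$, the even part of $N-N_0$ is $O(p^2/k)$. For $k\le40$ this is just smoothness. For $k\ge40$ all the cutoffs equal one, $N$ vanishes at $\boldsymbol\eta=0$, and $\partial_{\mathbf p}^2\partial_{\boldsymbol\eta}N=O(1/k)$. The integral is $O(k^{\omega-1})$.

(iii) If $k\ge4$ and $p\ge k/2$, the term $N_0$ contributes $O(1)$. So does $N$ when $k\le40$, by (14). For $k\ge40$, the part $q\le20$ contributes $O(k^{\omega-\sigma})$. In the part $q\ge20$, $N$ vanishes at $\boldsymbol\eta=0$, so $|N|\le K(k^{-1}+q^{-1})\bar b^2$. By (14) its integral is $O(k^{\omega-a})$.

In the last term of (21), write $\chi(q)b=\chi(k)(\mathbf e\cdot\mathbf k)P(\mathbf k)+b_1$. By incompressibility, the first piece gives $-\chi D^<_{\alpha\beta}(\mathbf x)h_{\alpha\beta}\chi$. The three sweeping terms now combine into

$$
\chi\Big[\tfrac12D_{\alpha\beta}(0)+\tfrac12D^<_{\alpha\beta}(0)-D^<_{\alpha\beta}(\mathbf x)\Big]h_{\alpha\beta}\,\chi .
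$$

This operator is bounded uniformly in $m$, since the square bracket is $O(1+|\mathbf x|^\xi)$ and $h$ is a Schwartz function.

It remains to treat $b_1$. The modes $p\le1$ give the kernel $-\chi(k')\int d\mathbf p\,D\sum_{\mathbf e}(\mathbf e\cdot\boldsymbol\eta)\,\hat h(\boldsymbol\eta-\mathbf p)\,b_1$. It is bounded by parity, because $b_1$ vanishes at $\mathbf p=0$ and its first two $\mathbf p$ derivatives are bounded uniformly in $\mathbf k$. For $p\ge1$ we have $|b_1|\le Kp$ if $p\le k/2$, and $|b_1|\le K(\bar b+k)$ otherwise. Hence

$$
\int_{p\ge1}D\,p^{-a}|b_1|^2\,d\mathbf p\le K(1+k^{\omega-a}),\qquad\int_{p\ge1}D\,p^{a}\,d\mathbf p\le K.
$$

By the Cauchy–Schwarz inequality, the operator with kernel $Db_1 1_{p\ge1}$ maps $\psi$ to a field of squared norm at most $K(1+k^{\omega-a})[\psi]$. This term is therefore admissible too, which proves (20) and (19).

We combine the two steps in the operators

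$$
Y_R=\sum_{j\ge0}2^{ja/2}(1-O_{2^jR}),\qquad I_R=(Rk)^\omega+Y_R .
$$

Let $\tau$ be uniformly distributed on $[1,2]$ and independent of the velocity. Since $Y_2\le2^{-a/2}Y_1$, Eqs. (17) and (19) give

$$
\langle I_2[\tilde\psi_\tau]\rangle\le2^{-a/2}\,Y_1[\psi_0]+K_1\|\psi_0\|^2 \qquad(\kappa\le1) \tag{22}
$$

with a fixed constant $K_1$.

For each $M$, the set $\mathcal K_M=\{\|\psi\|=1,\ I_1[\psi]\le M\}$ is compact in $L^2$. Indeed, its members have uniformly small tails at large $k$, and $\|\psi-O_\rho\psi\|^2\le M\rho^{-a/2}$ for dyadic $\rho$. The operator $O_\rho$ is compact on fields with bounded wavenumbers, and the set is closed by Fatou's lemma.

The third step is the source of intermittency. We claim that for each $M$ there is $c_M>0$ such that

$$
\langle\|\psi_1\|\rangle\le1-c_M\qquad\text{for all }\psi_0\in\mathcal K_M\text{ and }0<m,\kappa\le1. \tag{23}
$$

Suppose instead that $\langle\|\psi_1\|\rangle\to1$ along a sequence of initial states and parameters. The evolution is a linear contraction in mean square and $\mathcal K_M$ is compact. We may therefore take all the initial states equal to a single $\psi_*\in\mathcal K_M$. The supermartingale property then gives

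$$
\sup_{t\le1}\big\langle(\|\psi_t\|-1)^2\big\rangle\le2-2\langle\|\psi_1\|\rangle\to0. \tag{24}
$$

Let $\mathbf w$ be a real solenoidal field with $\hat{\mathbf w}\in C_c^\infty(\mathbb R^d\setminus0)$. Let $\mathcal E_t$ be the Girsanov density that adds the steady flow $\lambda\mathbf w$ to the velocity in the moving frame. Its mean is one, and $\langle\mathcal E_t^2\rangle\le e^{K_{\mathbf w}\lambda^2}$ for $t,m\le1$. By (24), the field $\bar\psi_t=\langle\mathcal E_t\tilde\psi_t\rangle$ has $\sup_{t\le1}\|\bar\psi_t\|\le1+o(1)$ for fixed $\lambda$. The same holds if $\lambda\to\infty$ slowly enough along the sequence. In the weak sense,

$$
\begin{aligned}
\partial_t\bar\psi&=\mathcal M\bar\psi+\lambda\big(B_{\mathbf w}-\mathbf w^<(0)\cdot\nabla\big)\bar\psi,\\
\mathcal M&=-\tfrac12(\Gamma+\gamma)+\tfrac12D^<_{\alpha\beta}(0)\partial_\alpha\partial_\beta-\partial_\alpha B_{\mathbf D_\alpha^<}.
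\end{aligned}\tag{25}
$$

Let $\boldsymbol\varphi$ be a solenoidal test field with $\hat{\boldsymbol\varphi}\in C_c^\infty(\mathbb R^d\setminus0)$. Parity gives $\Gamma+\gamma=D^<_{\alpha\beta}(0)k_\alpha k_\beta+O(1+k^2)$. Up to a term $O(|\hat{\boldsymbol\varphi}|)$, the Fourier transform of $\mathcal M^*\boldsymbol\varphi$ is therefore

$$
\int_{p\le1}d\mathbf p\,D\sum_{\mathbf e}(\mathbf e\cdot\mathbf k)\Big[b^T\hat{\boldsymbol\varphi}(\mathbf q)-(\mathbf e\cdot\mathbf k)\hat{\boldsymbol\varphi}(\mathbf k)\Big].
$$

The bracket is smooth in $\mathbf p$ and vanishes at $\mathbf p=0$. By parity the integral is bounded, and it has bounded support in $\mathbf k$. Thus $\|\mathcal M^*\boldsymbol\varphi\|$ is bounded uniformly in $m,\kappa\le1$.

On the time scale $1/\lambda$, the term $\mathcal M$ consequently disappears. Any weak limit $Z_t$ of $\bar\psi_{t/\lambda}$ satisfies, for $0\le t\le1$,

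$$
\partial_tZ=\big(B_{\mathbf w}-\mathbf w^<(0)\cdot\nabla\big)Z,\qquad Z_0=\psi_*,\qquad\|Z_t\|\le1. \tag{26}
$$

In words, no smooth steady flow can amplify the norm of $\psi_*$. We now show that this is impossible.

At large $k$, $B_{\mathbf w}$ is a first-order pseudodifferential operator whose principal symbol on solenoidal fields is the scalar $i\,\mathbf w(\mathbf x)\cdot\mathbf k$. The remaining part connects bounded sets of wavenumbers, and it is Hilbert–Schmidt because $\sigma>0$. Hence

$$
S_{\mathbf w}=B_{\mathbf w}+B_{\mathbf w}^*,\qquad Q_{\mathbf w}=B_{\mathbf w}^*S_{\mathbf w}+S_{\mathbf w}B_{\mathbf w}
$$

are bounded, their first-order terms having cancelled. Equation (26) is a bounded perturbation of a symmetric hyperbolic equation. Such equations generate strongly continuous groups on $L^2$ and $H^1$, and their weak solutions are unique [19]. Our test fields are dense in the solenoidal part of $H^1$, so $Z$ is this solution. With $\mathbf w_1=(\mathbf w^<(0)\cdot\nabla)\mathbf w$, differentiating twice gives

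$$
\|Z_t\|^2=1+t\,S_{\mathbf w}[\psi_*]+\tfrac12t^2\,(Q_{\mathbf w}+S_{\mathbf w_1})[\psi_*]+o(t^2).
$$

Using both $\mathbf w$ and $-\mathbf w$ shows that $S_{\mathbf w}[\psi_*]=0$ for every allowed field, including $\mathbf w_1$. It follows that

$$
Q_{\mathbf w}[\psi_*]\le0\qquad\text{for every allowed }\mathbf w. \tag{27}
$$

Next we integrate (27) over the translates $\mathbf w(\cdot-\mathbf x')$ with the weight $h(\mathbf x'/\Lambda)$, and let $\Lambda\to\infty$. Up to a positive constant, this multiplies the kernel $Q_{\mathbf w}(\mathbf k',\mathbf k)$ by the approximate identity $\Lambda^d\hat h(\Lambda(\mathbf k'-\mathbf k))$. The kernel is continuous for $k,k'\ne0$ and bounded where $k$ and $k'$ are comparable. The only other contribution comes from $k,k'\le3/\Lambda$, where the bound $\bar b$ gives

$$
|Q_{\mathbf w}|\le K\big[(kk')^{1+s}+k^{1+s}k'^{(\sigma-d)/2}+k'^{1+s}k^{(\sigma-d)/2}\big].
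$$

After multiplication by $\Lambda^d$, this block has Hilbert–Schmidt norm $O(\Lambda^{-2-2s}+\Lambda^{-1})\to0$. Hence (27) also holds for the multiplier $Q_{\mathbf w}(\mathbf k,\mathbf k)$.

Take for $\hat{\mathbf w}$ the columns of $w_0(p)P(\mathbf p)$, with real $w_0\in C_c^\infty(0,\infty)$, and add the results. The multiplier becomes $2\int d\mathbf p\,w_0^2\,[(k/q)^{2s}G-V]$. Since $w_0$ is arbitrary,

$$
J(p)\equiv\int d\mathbf k\;k^2\,\Omega_\zeta(p/k)\,|\hat\psi_*(\mathbf k)|^2\le0\quad\text{for almost all }p. \tag{28}
$$

We have $k^\omega[\psi_*]\le M$, so Fubini's theorem applies for $\xi\le\xi'<2$:

$$
\int_0^\infty J(p)\frac{dp}{p^{1+\xi'}}=\int d\mathbf k\,k^{2-\xi'}|\hat\psi_*|^2\ \int_0^\infty\Omega_\zeta(\rho)\frac{d\rho}{\rho^{1+\xi'}} .
$$

At $\xi'=\xi$ the right side vanishes, because $\Phi(\zeta)=0$. Together with (28), this forces $J=0$ almost everywhere. The Mellin transform of $\Omega_\zeta$ then vanishes for all $\xi<\xi'<2$, and so $\Omega_\zeta=0$ almost everywhere.

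This contradicts (3)–(5). If $s>0$, then $\Omega_\zeta(\infty)$ is a negative multiple of $\mathcal N$. If $s<0$, the gain term is unbounded at large $\rho$ unless $\mathcal N'=0$. That happens only for $d=2$, $\mathcal A=1$, where $G=O(\rho^{-2})$ and the limit is negative as before. If $s=0$, then $\mathcal A\ne0$, and

$$
\Omega_\zeta(\infty)\propto\mathcal A\,[(d-2)\mathcal A-1],\qquad\lim_{\rho\to0}\rho^{-2}\Omega_\zeta\propto\mathcal A\,[(d^2-2)\mathcal A-d].
$$

These cannot vanish together for $d\ge2$. The claim (23) is proved.

The fourth step is to iterate over the scales. We combine (22) and (23) in a weighted norm, as in the proof of Harris' theorem by Hairer and Mattingly [20]:

$$
\|\psi\|_R^2=\|\psi\|^2+\varepsilon I_R[\psi].
$$

Let $\|\psi_0\|=1$ and $I=I_1[\psi_0]$. Choose $\delta_0>0$ and $M$ so that $2^{-a/2}I+K_1\le(1-\delta_0)I$ whenever $I\ge M$. In that case (22) gives

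$$
\langle\|\tilde\psi_\tau\|_2^2\rangle\le1+\varepsilon(1-\delta_0)I\le\frac{1+\varepsilon(1-\delta_0)M}{1+\varepsilon M}\,\|\psi_0\|_1^2 .
$$

If $I\le M$, then (22), (23) and $\tau\ge1$ give

$$
\langle\|\tilde\psi_\tau\|_2\rangle\le1-c_M+\sqrt{\varepsilon(M+K_1)}\le1-c_M/2,
$$

provided $\varepsilon$ is small enough. In both cases $\langle\|\tilde\psi_\tau\|_2\rangle\le(1-\delta)\|\psi_0\|_1$, where $\delta>0$ depends only on $d$, $\xi$ and $\mathcal A$. Rescaling, and moving with the modes $p\le1/R$, we obtain

$$
\big\langle\|\tilde\psi_{\tau R^\omega}\|_{2R}\big\rangle\le(1-\delta)\,\|\psi_0\|_R\qquad(\ell\le R\le1/m). \tag{29}
$$

Now let $\psi_0$ correspond to $U_r$, observed at the origin. It is a rescaled copy of a fixed field, with $\|\psi_0\|^2$ comparable to $r^\zeta$. At $r=1$ it is $O(|\mathbf x|^{-(d+\sigma)/2})$ at large distances, its transform is $O(k^{(\sigma-d)/2})$ at small $k$, and $k^a[\psi_0]$ is finite. Therefore

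$$
k^a[\psi_0]\le Kr^{-a}\|\psi_0\|^2,\qquad(1-O_\rho)[\psi_0]\le K(r/\rho)^a\|\psi_0\|^2\quad(\rho\ge r). \tag{30}
$$

Put $R_0=\max(r,\ell)\le1$, so that $Y_{R_0}[\psi_0]\le K\|\psi_0\|^2$. Apply (22) at the scale $R_0$. Then apply (29) at the scales $2R_0,4R_0,\dots$ up to $\sqrt{R_0}$, using the Markov property and a fresh $\tau$ each time. The elapsed time is $t_1\le KR_0^{\omega/2}$, and

$$
\langle\|\psi_{t_1}\|\rangle\le KR_0^{\mu_1}\|\psi_0\|,\qquad\mu_1=-\tfrac12\log_2(1-\delta).
$$

Split the integral in (18) at $t_1$. The early part has mean at most $KR_0^{\omega/2}\|\psi_0\|^2$. The late part has conditional mean at most $K\|\psi_{t_1}\|^2$. By Jensen's inequality,

$$
\langle|U_r|\rangle\le KR_0^{\mu}\,r^{\zeta/2},\qquad\mu=\min(\mu_1,\omega/4). \tag{31}
$$

To complete (7) we need the lower bound on the variance; the upper bound is (18). Normalize $\|\psi_0\|=1$. Since $a<\xi$,

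$$
2\kappa k^2\le K\ell^a\big(ck^{\omega+a}+2\kappa k^{2+a}\big).
$$

By (16) and (30), the total diffusive loss of $\langle\|\psi_t\|^2\rangle$ is at most $K(\ell/r)^a$. Together with (13), this gives $\langle\|\psi_t\|^2\rangle\ge c_0>0$ for $t\le m^{-\omega}$, once $r/\ell$ is large enough.

By (17) we can fix $T_0\ge1$ so that the wavenumbers $k>1/2$ carry at most $c_0/4$ for $t\ge T_0/2$. By (19) and (30) we can then fix $\rho$ so that the wavenumbers $k<8/\rho$ carry at most $c_0/4$ for $t\le T_0$. On the remaining shell $\hat F$ is uniformly positive. Integrating over $T_0/2\le t\le T_0$ gives $\langle X\rangle\ge c\|\psi_0\|^2$, and (7) follows.

For the unsmoothed field with $\mathcal A\ne0$, we sharpen (18) in the dissipative range. Take

$$
y=\min\{k^a,\ 1,\ (k_*/k)^{\sigma+a}\},\qquad k_*\ge1.
$$

For $k>k_*$, use parity in (15) when $p\le k/2$, and use (14) otherwise. This gives

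$$
\mathcal Ly\le k^\omega y\,\big[K(k/k_*)^a-2(k\ell)^\xi\big],
$$

which is negative if $k_*\ell$ is a large enough constant. So (18) holds with this $y$. It shows that $U_r$ converges in mean square as $r\to0$, and that

$$
\langle u_\alpha^2\rangle\le K\ell^\zeta,\qquad\langle(u_\alpha-U_r)^2\rangle\le K\ell^\zeta(r/\ell)^a\quad(r\le\ell).
$$

Smoothing increases the variance at most by a constant factor, so (7) at $r=K\ell$ gives $\langle u_\alpha^2\rangle\ge c\ell^\zeta$. Finally, by (31),

$$
\langle|u_\alpha|\rangle\le K\ell^{\zeta/2}\Big[(\ell/r)^{\sigma/2}\ell^\mu+(r/\ell)^{a/2}\Big].
$$

The choice $r/\ell=\ell^{2\mu/(\sigma+a)}$ makes the bracket $O(\ell^{\mu a/(\sigma+a)})$. Decreasing $\mu$ accordingly completes the proof.

The argument applies equally to Kraichnan's passive scalar. One drops the projectors and sets $b=(k/q)^s\,\mathbf e\cdot\mathbf k$, so that $G=V=k^2q^2\sin^2\theta/p^2$. The same inversion as for $\mathcal A=0$ gives $\zeta=2-\xi$ and condition (6). The bound $\bar b$ is that of the case $\mathcal A=0$, we have $s>0$, and the angular mean of $V$ tends to $(d-1)/d\neq0$. These facts and the behavior of $b$ at small $p$ are all that the proof uses. *Equations (7) and (8) therefore hold for the increments of the scalar, with $\zeta=2-\xi$, for every $0<\xi<2$ and $d\ge2$.*

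It is useful to compare with perturbation theory. For even $n$, the first-order result of Ref. [9] predicts

$$
\frac{\langle|\mathbf u|^n\rangle}{\langle\mathbf u^2\rangle^{n/2}}\propto(L/\ell)^{\delta_n},\qquad\delta_n=\frac{\xi\mathcal A^2(d-1)\,n(n-2)}{2\mathcal N}+O(\xi^2).
$$

For $\mathcal A\neq0$ our result gives $\delta_n\ge\mu(n-2)$ throughout the range (6). The anomaly thus cannot vanish or change sign at any finite $\xi$ in that range. The value of $\mu$ is not explicit, because (23) rests on compactness. We do not prove that moments of order $n>2$ are finite or follow exact power laws, and we do not treat the threshold at which $\Phi$ has a double root.

In summary, the statistical conservation law that fixes the pair exponent also forces intermittency. It makes the squared norm of the adjoint field a martingale in the inertial range, and the positivity of the transfer rates keeps that field localized at the running scale. The norm of a localized field must fluctuate by a definite amount, since otherwise the velocity modes of each wavenumber would conserve it separately. These fluctuations accumulate octave by octave and produce the power laws (7) and (8), with or without pressure.
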